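# Prismatic crystals and a $p$-adic monodromy theorem without Frobenius

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify vector bundles on the absolute (log-) prismatic site of a smooth (resp. semi-stable) formal scheme over $\mathcal O_K$. We do not invert $p$, truncate modulo the prismatic ideal, or assume a Frobenius structure. These crystals embed fully faithfully into crystals on the perfect site. The image is cut out by Sen operators and a monodromy operator at one point of each component of the special fibre. We deduce that an $\mathbb A_{\inf}$-local system on a smooth rigid space is étale locally a log-prismatic crystal if and only if the Sen operators of its positive Frobenius twists vanish.

## 1. Introduction

### 1.1. Main theorems

Gao, Min and Wang [GMW] classify crystals over $\mathcal O_\Delta[1/p]/\mathcal I^m$ by a condition on Sen weights. In this paper we solve the corresponding problem for $\mathcal O_\Delta$ itself.

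Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field $k$, and let $C=\widehat{\overline K}$. Fix a uniformizer $\pi$, with Eisenstein polynomial $E(u)$ of degree $e$. Both $p$ and $e$ are arbitrary. Let $\mathfrak X$ be a quasi-compact smooth (resp. semi-stable) formal $\mathcal O_K$-scheme, and put $*=\emptyset$ (resp. $*=\log$). We use the following objects.

- $\mathrm{Vect}(\mathfrak X_{\Delta,*})$ is the category of crystals of finite projective $\mathcal O_\Delta$-modules on the absolute (log-) prismatic site.
- $\mathrm{Vect}(\mathfrak X_\Delta^{\rm perf})$ is its analogue on the site of perfect prisms, which does not depend on $*$ [GMW, §17]. Its objects are *perfect crystals*.
- An *$\mathbb A_{\inf}$-local system* on a smooth rigid space $X$ is a finite locally free $\mathbb A_{\inf}$-module on $X_{\text{proét}}$. Every perfect crystal $\mathbb M$ gives one on the generic fibre. Its fibre $\mathbb M_y$ at a classical point is an *$A_{\inf}$-representation*, that is, a finite free $A_{\inf}$-module with a continuous semi-linear Galois action.
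- An *unramified point* of $\mathfrak X$ is an $\mathcal O_{K'}$-point with $K'/K$ finite unramified.

Put $a_\emptyset=E'(\pi)$ and $a_{\log}=\pi E'(\pi)$.

**Definition 1.1** (Sen operators). Let $M$ be an $A_{\inf}$-representation, and put $\theta_n=\theta\circ\varphi^n:A_{\inf}\to\mathcal O_C$. Let $\phi_n$ be the Sen operator of $M\otimes_{\theta_n}C$.

1. $M$ is *of de Rham type* if $\phi_n=0$ for all $n\ge1$.
2. $M$ is *$a_*$-small* if the eigenvalues of $\phi_0$ lie in $\mathbb Z+a_*^{-1}\mathfrak m_C$.

To a perfect crystal $M$ of de Rham type on $\mathcal O_K$ we attach a monodromy operator $N(M)$ on $M\otimes W(\bar k)[1/p]$; see Definition 8.1.

**Theorem 1.2.** *The restriction functor*
$$\mathrm{Vect}(\mathfrak X_{\Delta,*})\longrightarrow \mathrm{Vect}(\mathfrak X_\Delta^{\rm perf})$$
*is fully faithful. Let $Y$ be a set of unramified points meeting every irreducible component of the special fibre. A perfect crystal $\mathbb M$ lies in the essential image if and only if, for each $y\in Y$:*

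1. *$\mathbb M_y$ is of de Rham type;*
2. *$\mathbb M_y$ is $a_*$-small;*
3. *$N(\mathbb M_y)=0$ when $*=\emptyset$, and $pN(\mathbb M_y)$ is topologically nilpotent when $*=\log$.*

The conditions are rational and pointwise, while the conclusion is integral and global. Conditions (2) and (3) can be arranged by ramifying. This leads to a monodromy theorem.

**Theorem 1.3.** *Let $\mathbb M$ be an $\mathbb A_{\inf}$-local system on a connected smooth rigid space $X/K$. The following are equivalent.*

1. *$\mathbb M_y$ is of de Rham type for one classical point $y$.*
2. *$X$ has an étale cover by generic fibres of semi-stable formal schemes, over finite extensions of $K$, on each of which $\mathbb M$ comes from a log-prismatic crystal.*

*In particular, an $A_{\inf}$-representation of $G_K$ is of de Rham type if and only if it is log-prismatic over a finite extension of $K$.*

**Corollary 1.4** (Adding Frobenius).

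1. *Let $\mathfrak X$ be connected and semi-stable. An $F$-crystal on the perfect site descends to a log-prismatic $F$-crystal if and only if $\phi_1=0$ at one classical point.*
2. *Over a finite extension of $K$, every lattice in a de Rham representation of $G_K$ is the étale realization of a log-prismatic $F$-crystal.*

**Remark 1.5** (Earlier work).

1. Over $\mathcal O_\Delta[1/p]/\mathcal I^m$, only condition (2) of Theorem 1.2 is visible. The classification there is [GMW, Thm. 1.4], which builds on [BL], [AHLB] and earlier papers of the same authors. The problem of understanding crystals without Frobenius is raised, for instance, in [Liu].
2. For $\mathfrak X=\mathrm{Spf}\,\mathbb Z_p$, Bhatt–Lurie prove full faithfulness results for Frobenius pullback and for the $q$-de Rham prism [BL, §§3.6, 3.8]. Over $\mathcal O_C$, Morrow–Tsuji [MT] relate prismatic crystals to generalised representations that are assumed to be integrally trivial modulo $\mu$.
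3. With Frobenius, the classification by crystalline or semi-stable local systems is due to [BS23], [DL], [GR] and [DLMS]. Pointwise criteria are in [GY], and rigidity from a single point goes back to [LZ] and [Shi].
4. Anschütz, Le Bras, Rodríguez Camargo and Scholze [ALRS] prove decompletion for the rational analytic prismatization. That theory excludes $p=0$ and the crystalline point $u=0$, both of which are included here.

**Remark 1.6** (Scope). Theorems 1.2 and 1.3 appear to be new already for a point. Corollary 1.4(2) is known: it amounts to the $p$-adic monodromy theorem [Be] together with [DL]. Our proof uses neither.

Du [Du] has recently proved the local relative monodromy theorem for de Rham $\mathbb Q_p$-local systems. Theorem 1.3 requires a locally free $\mathbb A_{\inf}$-module but no Frobenius, so neither result contains the other. We do not treat analytic crystals.

**Construction 1.7** (Roadmap). Say that a perfect crystal has *level $\le n$* if its $n$-th Frobenius pullback is log-prismatic.

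1. Modulo $p^s$, every perfect crystal has finite level. In general the level grows with $s$.
2. Over a point, condition (1) bounds the level independently of $s$. Passing from rational to integral vanishing costs a power of $p$ at each $\theta_n$, and these losses must not accumulate. We prevent this with explicit cocycles, built from $\log(1-\pi/u)$, which alter one Sen operator at a time.
3. In higher dimension, the obstruction to lowering the level is detected at unramified points.
4. Once the level is finite, conditions (2) and (3) allow Frobenius descent to level $0$.

### 1.2. Structure of the paper

- Part One (§§2–4) describes the prismatic rings and proves Frobenius descent.
- Part Two (§§5–7) proves that the level is finite.
- Part Three (§§8–9) proves the global theorems.

The appendix extends Sen's theorem on finiteness of inertia to images that need not be $p$-adic Lie groups.

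## 2. Notations, conventions and tools

**Notation 2.1** (Charts). Put $W=W(k)$, $\mathfrak S=W[[u]]$ and $a=a_{\log}$. Call $R$ *small* if it is $p$-completely étale over
$$\mathcal O_K\langle T_0,\dots,T_r,T_{r+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_0\cdots T_r-\pi).$$
Let $S$ be its Breuil–Kisin log prism. Thus $S/E=R$, $u=T_0\cdots T_r$ and $\delta(T_i)=0$. Put $\mathfrak m=(p,u)$. The ring $S$ is free over $\varphi(S)$ on the monomials $T^\alpha$ with $0\le\alpha_i<p$.

Locally on the smooth locus, a monomial change of coordinates gives $r=0$ and $T_0=u$, without changing $S$. In such a chart, a *Teichmüller point* is an unramified point at which $T_1,\dots,T_d$ have Teichmüller values. It lifts to a $\delta$-map $S\to W(k')[[u]]$. An element of $R/p^s$ vanishing at all Teichmüller points is zero.

**Convention 2.2** (Stratifications). Unless stated otherwise, "crystal" means log-prismatic crystal. We also consider crystals modulo $p^s$, for $1\le s\le\infty$.

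Let $D^\bullet$ be the Čech nerve of the cover $S$. By [GMW, Lems. 4.3, 6.2],
$$D^l=S[x_{i,\lambda}]\{z_{i,\lambda}\}^\wedge,\qquad x_{i,\lambda}=\frac{T_{i,\lambda}}{T_{i,0}},\qquad z_{i,\lambda}=\frac{x_{i,\lambda}-1}{E},$$
where $0\le i\le d$ and $1\le\lambda\le l$. We omit $\lambda$ when $l=1$. The faces $D^1\to D^2$ are
$$p_2:\underline x\mapsto\underline x_1,\qquad p_1:\underline x\mapsto\underline x_2,\qquad p_0:(\underline T,\underline x)\mapsto(\underline T\,\underline x_1,\ \underline x_2/\underline x_1).$$
The degeneracy $\sigma:D^1\to S$ sets $\underline x=1$, and $\sigma_1:D^2\to D^1$ sets $\underline x_1=\underline x_2$.

A crystal is a finite projective $S$-module with a stratification. If it is free, it is given by a *cocycle*, that is, an invertible matrix $U$ over $D^1$ with
$$\partial U:=p_2U\cdot p_0U-p_1U=0.$$
For additive cochains write $dc=p_0c-p_1c+p_2c$.

Let $c\le s$. The obstruction to lifting a crystal $P$ from modulo $p^s$ to modulo $p^{s+c}$ lies in $H^2(\mathrm{End}(P/p^c))$. When it vanishes, the lifts form a torsor under the corresponding $H^1$.

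**Lemma 2.3** (Rigidity). *Let $\mathbb M$ be an $\mathbb A_{\inf}$-local system on a connected smooth rigid space. The eigenvalues of $\phi_n$ are independent of the classical point, up to Galois conjugation. If $\phi_n$ vanishes at one classical point, it vanishes at all of them.*

*Proof.* The first assertion is [GMW, Prop. 13.6], following [Shi], applied to $\varphi^{n*}\mathbb M\otimes\mathbb B_{\rm dR}^+$.

Suppose the eigenvalues are zero. By [GMW, Thms. 9.7, 15.1], the truncation modulo $t^2$ corresponds locally to a bundle over $\mathcal O_X[E]/E^2$ with an $E$-connection $(\nabla_i)$ and an operator $\phi$. These satisfy $[\phi,E]=E$ and $[\phi,\nabla_i]=\nabla_i$, and $\phi\bmod E$ specializes to the Sen operators.

Since $\phi\bmod E$ is nilpotent, we get $\nabla_i=E\nabla_i'$. Modulo $E$, the $\nabla_i'$ form a connection commuting with $\phi$. A horizontal endomorphism that vanishes at a point is zero. ∎

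**Lemma 2.4** (Tate–Sen). *There is a constant $c_0$ with the following property. For each finite Galois extension $F_0/K$ there is a finite extension $F_1/F_0$ such that the following holds.*

*Let $U:G_K\to\mathrm{GL}_h(\mathcal O_C)$ be a continuous cocycle with zero Sen operator and with $U\equiv1\bmod p^{c_0}$ on $G_{F_0}$. Suppose $U=1+p^n\eta$ on $G_F$, where $F/F_1$ is finite, $n\ge3$ and $\eta$ is integral. Then $p^2\eta$ is a coboundary on $G_F$ modulo $p^n$.*

*Proof.* By [BC, Prop. 3.2.6], there is an $F_1$ independent of $U$ over which $U$ is integrally cohomologous to a homomorphism
$$\mathrm{Gal}(F_1(\mu_{p^\infty})/F_1)\to1+p^2M_h(\mathcal O_{F_1}).$$
Its derivative is the Sen operator, so it is trivial. Hence $g(Y)=YU_g$ on $G_{F_1}$ for some $Y\in\mathrm{GL}_h(\mathcal O_C)$.

By Ax's theorem [Ax], an element of $C$ fixed by $G_F$ modulo $p^n$ is congruent modulo $p^{n-2}$ to an element of $F$. So $Y=Y_0(1+p^{n-2}y)$ with $Y_0\in\mathrm{GL}_h(\mathcal O_F)$. Then $(g-1)y\equiv p^2\eta_g\bmod p^n$. ∎

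## 3. Structure of the prismatic rings

### 3.1. Bases

Write $A\langle z\rangle$ for a divided power polynomial algebra, completed when $A$ is. Bases like those below are used in [AKN] to describe the Nygaard filtration.

**Lemma 3.1.** *Let $\mathcal D$ be the $\delta$-$\mathfrak S$-algebra generated by $z$ subject to $\delta(x)=0$, where $x=1+Ez$. For $m=\sum m_jp^j$ with $0\le m_j<p$, put $b_m=\prod_j\delta^j(z)^{m_j}$.*

1. *The $b_m$ form an $\mathfrak S$-basis of $\mathcal D$. In $\mathrm{Frac}(\mathfrak S)[x]$, the element $b_m$ has degree $m$ and leading coefficient $\prod_{j\ge0}\varphi^j(E)^{-\lfloor m/p^j\rfloor}$, up to a unit. It vanishes at $x=1$ if $m>0$.*

   *More generally, let $t$ be a variable with $\delta(t)=0$. The $\delta$-$\mathfrak S[t]$-algebra generated by $v$ subject to $\delta(t+Ev)=0$ is $\bigoplus_m\mathfrak S[t]\,t^mb_m$, through $v=tz$.*
2. *The $\mathfrak S[x]$-algebra $\mathcal B$ generated by $\varphi(\mathcal D)$ has the two $\mathfrak S$-bases $\{(x-1)^i\varphi(b_m)\}_{0\le i<p,\,m\ge0}$ and $\{E^mb_m\}_{m\ge0}$.*
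3. *Modulo $E$, the element $b_m$ is a unit multiple of $z^{[m]}$. Modulo $u$, the elements $b_0,\dots,b_m$ and $z^{[0]},\dots,z^{[m]}$ have the same $W$-span.*

*Proof.* (1) We treat general $t$. Map the algebra to $\mathrm{Frac}(\mathfrak S[t])[t']$ by $v\mapsto(t'-t)/E$. Then $\delta^jv$ has degree $p^j$ and leading coefficient $\ell_j=\delta^j(1/E)$.

Suppose $\ell_j=\epsilon/(E^{p^j}\varphi(E)^{p^{j-1}}\cdots\varphi^j(E))$ with $\epsilon\in\mathfrak S^\times$. Then
$$\alpha_j:=\varphi^{j+1}(E)\frac{\ell_{j+1}}{\ell_j^p}=\frac{\varphi(\epsilon)\epsilon^{-p}E^{p^{j+1}}-\varphi^{j+1}(E)}p$$
lies in $\mathfrak S$ and has unit constant term. By induction we obtain the leading coefficients, and hence linear independence.

Give $\delta^jv$ weight $p^j$. The relation $\delta^{j+1}(t+Ev)=0$ expresses $\varphi^{j+1}(E)\delta^{j+1}v$ as a polynomial of weight $\le p^{j+1}$ in $v,\dots,\delta^jv$. Using the earlier relations, this polynomial is $\alpha(\delta^jv)^p$ plus a combination of the $b_m(v)$ with $m<p^{j+1}$. Comparing leading coefficients gives $\alpha=\alpha_j$, a unit. So the $b_m(v)$ span. Finally, $b_m(tz)=t^mb_m(z)$.

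(2) The first family is a basis by (1). Put $f_j=E^{p^j}\delta^jz$. The ring $\mathcal B$ is a $\delta$-ring containing $f_0$, and
$$f_{j+1}=\delta(f_j)-\delta(E^{p^j})\varphi(\delta^jz).$$
Hence $E^mb_m\in\mathcal B$. In each degree, the two families have the same leading coefficient up to a unit.

(3) By (2), we have $\varphi(\delta^jz)\in E\mathcal D$. So $(\delta^jz)^p\equiv-p\,\delta^{j+1}z\bmod E$, which gives the first assertion.

Modulo $u$, the ring $W\langle z\rangle$ is a $\delta$-ring because $\varphi(z)\in pW[z]$. It therefore contains $b_m$, whose leading coefficient in $z$ is a unit times $1/m!$. ∎

**Construction 3.2.** With multi-indices, $D^l=\widehat\bigoplus_m S\,b_m$. Define subrings
$$B^l=\widehat\bigoplus_m S\,E^{|m|}b_m,\qquad B^l_{(j)}=B^l+E^jD^l,\qquad \widehat B^l=\bigcap_jB^l_{(j)}=\prod_m S\,E^{|m|}b_m.$$
By Lemma 3.1, $B^l$ is free over $\varphi(D^l)$ on the monomials in $\underline T,\underline x_1,\dots,\underline x_l$ with exponents in $[0,p)$. Thus all three are cosimplicial subrings. We record three consequences.

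- **(a)** $D^l/E=R\langle z_{i,\lambda}\rangle$. The faces are $R$-linear, and $p_0z_i=(z_{i,2}-z_{i,1})/(1+a\sum_{j\le r}z_{j,1})$.
- **(b)** $B^l/u=(S/u)\langle x_{i,\lambda}-1\rangle$ is the usual log divided power nerve. Stratified modules over it are modules with quasi-nilpotent integrable log connection [Ka, §6]. In $B^l/\mathfrak m$, the element $E^{|m|}b_m$ is a unit multiple of $(x-1)^{[m]}$.
- **(c)** $\varphi(\ker\sigma)\subset E\ker\sigma$. So for any cocycle $U$, we have $\varphi(U)\equiv1\bmod E$ and $\varphi^n(U)\to1$.

When $r=0$, Lemma 3.1 identifies the non-logarithmic Čech nerve with
$$D_\emptyset^l=\widehat\bigoplus_m S\,u^{m_0}b_m\subset D^l,$$
where $m_0$ is the total degree in the variables $z_{0,\lambda}$.

**Definition 3.3.** The *residue* of $c=\sum c_mb_m\in D^1$ is the tuple of coefficients of $z_0,\dots,z_d$, taken modulo $E$. The residue $(\rho_0,\dots,\rho_d)$ of a crystal is that of its stratification.

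Let $P$ be a crystal with $s=\infty$, and let $y$ be an unramified point. The cocycle of $y^*P$ modulo $u$ has the form $x^{N_y(P)}$, which defines the *monodromy operator* $N_y(P)$.

This operator is computed on the log prism $(W(k'),(p))$, so it depends only on the specialization of $y$. Since $p^mN_y(N_y-1)\cdots(N_y-m+1)\to0$, the operator $pN_y(P)$ is topologically nilpotent. Also $N_y(\varphi^*P)=p\,\varphi^*N_y(P)$.

For $r=0$ and $s=\infty$, [GMW, Lem. 6.7, §§13, 15] give
$$U\equiv\exp\Big(\sum_{i\ge1}\rho_iz_i\Big)(1+az_0)^{\rho_0/a}\bmod E,\qquad[\rho_0,\rho_i]=a\rho_i\quad(i\ge1).\tag{3.1}$$
Here $\rho_1,\dots,\rho_d$ are nilpotent, and $\rho_0/a$ specializes to $\phi_0$ at classical points, up to conjugation.

### 3.2. Cohomology comparison

**Lemma 3.4.** *Let $P$ and $P'$ be finitely generated $S$-modules, stratified over $D^\bullet$ and $B^\bullet$ respectively. The following maps are quasi-isomorphisms:*

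1. *$\varphi:P\otimes D^\bullet\to\varphi^*P\otimes B^\bullet$;*
2. *$P'\otimes B^\bullet\to P'\otimes B^\bullet_{(d+1)}$.*

*Proof.* (1) Grade $B^l$ by tuples $(\chi_0,\dots,\chi_l)$ of elements of $(\mathbb Z/p)^{d+1}$, recording the exponents of the $T_{i,\lambda}$ modulo $p$. The degree zero part is $\varphi(D^l)$. Faces insert a zero, and degeneracies add adjacent entries.

On a component whose first nonzero entry is $\chi_\lambda$, let $H=(-1)^{\lambda-1}\sigma_{\lambda-1}$, with $H=0$ if $\lambda=0$. The cosimplicial identities give $dH+Hd=1$ on the sum of the components of nonzero degree.

(2) We use the double complex of [BdJ]. By flatness and completeness we may assume $\mathfrak mP'=0$. Write bars for reduction modulo $u$. Then $\bar B_{(j)}=\bar B+p^j\bar D$. Use this formula also for $j<0$, and put $\bar B_{(\infty)}=\bar B$.

Let $\Lambda_l$ be the free abelian group on the $d\log T_{i,\lambda}$, for $0\le\lambda\le l$. The connection on $P'$ defines a double complex
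$$P'\otimes\bar B^l_{(j-q)}\otimes\textstyle\bigwedge^q\Lambda_l.$$
The cosimplicial group $\Lambda_\bullet$ is homotopic to zero, so the columns with $q>0$ are contractible. The total complex therefore computes $P'\otimes B_{(j)}^\bullet$.

Now fix $l$. Use the basis $d\log T_i,\ dx_{i,\lambda}$, and filter the row by the number $q_0\le d+1$ of factors $d\log T_i$. The graded pieces are sums of copies of
$$P'\otimes_W\bigoplus_{m,J}W\,p^{\min(|m|+|J|,\,j-q_0)}z^{[m]}dz_J.$$
In each weight $|m|+|J|>0$ this is contractible, by the divided power Poincaré lemma. In weight zero it is $P'$ whenever $j\ge d+1$. So the rows for $j=\infty$ and $j=d+1$ are quasi-isomorphic. ∎

## 4. Local Frobenius descent

The results of this section are absolute analogues of the Frobenius descent in [Og] and [MT].

### 4.1. Analysis of stratifications

We work modulo $p^s$, with $1\le s\le\infty$.

**Lemma 4.1.**

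1. *If an ideal $\mathfrak r\subset R/p^s$ contains the entries of the residue of a cocycle $U$, then $U\equiv1\bmod(E,\mathfrak r)$.*
2. *Let $c\in B^1_{(j)}$ with $dc\in B^2_{(j+1)}$. If $j=0$, assume that $c$ has zero residue. Then $c\in B^1_{(j+1)}$.*
3. *A cocycle with zero residue has entries in $\widehat B^1$.*

*Proof.* A homogeneous divided power polynomial $V$ of degree $\ge2$ satisfying
$$V(\underline z_2)=V(\underline z_1)+V(\underline z_2-\underline z_1)$$
is zero, as one sees from the terms linear in $\underline z_1$. For (1), apply this to the lowest homogeneous component of $U-1$.

For (2), subtract the terms with $|m|\le j$, which lie in $B^1$. Then $c=E^jV$, where $V$ involves only degrees $>j$. Modulo $E$, the element
$$(p_0E/E)^jp_0V-p_1V+p_2V$$
has degree $\le j$. The observation above, applied to the lowest component of $V$, gives $V\equiv0\bmod E$.

For (3), part (1) gives $U\in B_{(1)}$. Suppose $U=U'+E^jV$ with $j\ge1$, where $U'$ has entries in $B^1$ and $\sigma U'=1$. Then
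$$0=\partial U\equiv\partial U'+d(E^jV)\bmod E^{j+1},$$
and (2) gives $U\in B_{(j+1)}$. ∎

Let $A^\bullet$ denote either $B^\bullet$ or, when $r=0$, $D_\emptyset^\bullet$. In the second case put $\widehat A=\bigcap_j(A+u^jD)$. In both cases $A/\mathfrak m$ is a divided power polynomial algebra over $R/\pi$. Its variables $v_i$ are the $x_i-1$ in the first case, and $uz_0,z_1,\dots,z_d$ in the second. The ring $\widehat A/\mathfrak m$ consists of divided power series in these variables, and faces are computed termwise.

**Lemma 4.2.** *A cocycle $U$ over $\widehat A^1$ that is polynomial modulo $\mathfrak m\widehat A^1$ has entries in $A^1$.*

*Proof.* Suppose $U=(1+c)U'$, with $U'$ over $A^1$ and $c$ over $\mathfrak m^l\widehat A^1$, where $l\ge1$. By the cocycle condition,
$$p_2c+\mathrm{Ad}(p_2U')\,p_0c-p_1c$$
is polynomial modulo $\mathfrak m^{l+1}$.

Apply $\sigma_1\circ\partial/\partial v_{i,2}$. The first term vanishes. The second becomes a polynomial: since $\sigma_1p_0(v_j)=0$, only the terms of $c$ of degree $\le1$ contribute. The third becomes $-\partial c/\partial v_i$.

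So all partial derivatives of $c$ are polynomial modulo $\mathfrak m^{l+1}$, and hence so is $c$. By induction on $l$, the coefficients of $U$ in the basis of $A^1$ tend to zero. ∎

### 4.2. From stratifications to Frobenius pullbacks

**Proposition 4.3.** *Let $P$ be a crystal modulo $p^s$ on a small $R$, with zero residue. Assume one of the following.*

- **(i)** *$P/p$ is a Frobenius pullback.*
- **(ii)** *$s=\infty$. At every unramified point $y$, the operator $N_y(P)$ is topologically nilpotent and $(\varphi^{-1})^*P_y^{\rm perf}$ is $a$-small.*

*Then $P$ is the Frobenius pullback of a crystal modulo $p^s$.*

*Proof.* **Step 1: the stratification is defined over $B^\bullet$.** This is a local statement, so let $P$ be free with cocycle $U$. By Lemma 4.1, $U=\sum U_m E^{|m|}b_m$. By Lemma 4.2, it suffices to show that $U$ is polynomial modulo $\mathfrak m\widehat B^1$. This is clear in case (i).

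Assume (ii). Modulo $\mathfrak m$, the cocycle is the Taylor series of an integrable log connection $(\nabla_i)$. It is polynomial exactly when the $p$-curvatures $\nabla_i^p-\nabla_i$ are nilpotent. Up to units, their matrices are the reductions of the $U_{p\mathbf 1_i}$, where $\mathbf 1_i$ is the $i$-th unit vector. Since $R/\pi$ is reduced, we may check nilpotence on the smooth locus. So assume $r=0$.

Let $X_\infty$ be the perfectoid cover over $C$ attached to the chart. For $c\in p\mathbb Z_p^{d+1}$, map $D^1$ to $\mathbb A_{\inf}(X_\infty)$ by $T_i\mapsto[T_i^\flat]$ and $x_i\mapsto[\epsilon]^{c_i}$. Then apply $\theta\varphi^{-1}$, and write $f(c)$ for the image of $f$.

Put $\kappa=\theta(([\epsilon]-1)/E)$, which has valuation $1/(p-1)$. We have $x_i(c)=1$, and $\varphi(b_m)(c)$ is a unit times $(\kappa c)^{[m]}$. Thus the partial sums of $U(c)$ are polynomials in $c$ with integral coefficients. They converge uniformly in $c$, because the image of $E$ is topologically nilpotent.

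Each coefficient of an integral power series is uniformly approximated by divided differences. The partial sums therefore also converge coefficientwise. So $U(c)$ is an integral power series and may be differentiated termwise.

For $f\in\mathcal B$, the linear coefficient of $f(c)$ is $\kappa$ times the image of $p^{-1}\varphi(E)f'(1)$. One checks this on the first basis in Lemma 3.1(2), using $(\delta^jz)'(1)=1/\varphi^j(E)$. Among the $E^mb_m$, only $m=p$ contributes. Hence the linear part of $U(c)$ is $\kappa\sum c_i\Theta_i$, where
$$\Theta_i=-\delta(E)\,U_{p\mathbf 1_i}\bmod\varphi(E).$$

Evaluate the cocycle condition at $(c,c+c')$ and differentiate at $c'=0$. This gives
$$\frac{\partial U}{\partial c_i}=\frac{\kappa}{1+a\kappa c_0}\,U(c)\,\Theta_i.$$
Equality of mixed derivatives yields $[\Theta_0,\Theta_i]=a\Theta_i$ for $i\ge1$. So these $\Theta_i$ are nilpotent.

We also obtain $U(c_0,0,\dots,0)=(1+a\kappa c_0)^{\Theta_0/a}$. Let $c_0(g)$ be the Kummer cocycle of $\pi$ and $\chi$ the cyclotomic character. Then
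$$1+a\kappa c_0(g)=\chi(g)\,\kappa/g(\kappa).$$
Thus, at a Teichmüller point, $\Theta_0/a$ is the operator $\phi_0$ of $(\varphi^{-1})^*P_y^{\rm perf}$. By $a$-smallness, the eigenvalues of $\Theta_0$ lie in $\mathfrak m_C$. Hence $\Theta_0$ is nilpotent modulo $\mathfrak m$.

**Step 2: descent along $\varphi$.** Killing the $\varphi(b_m)$ with $m\ne0$ maps $B^\bullet$ onto the nerve of the scaling action of $\mu_p^{d+1}$ on $S$. So $P$ is $\mu_p^{d+1}$-equivariant. Let $P_0$ be its invariant part. By the graded Nakayama lemma, $P=S\otimes_{\varphi(S)}P_0$ if the stabilizers of closed points act trivially on the fibres. This holds in case (i).

In case (ii), the stabilizers are products of the factors $\mu_p$ attached to the divisors $T_i=0$. Triviality of such an action is locally constant along the divisor, so we test it at a smooth point $y$. There the action is the restriction of the stratification $x^{N_y(P)}$ modulo $p$. Since $N_y(P)$ is nilpotent modulo $p$, this is an iterated extension of trivial stratifications. So $\mu_p$ acts trivially.

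Locally, choose a basis in $P_0$. Then $U$ maps to $1$ in $S[\underline x]/(x_i^p-1)$. Restrict either the first or the second arrow in the cocycle condition to $\mu_p^{d+1}$. This shows that $U$ has degree $(0,0)$ for the grading in Lemma 3.4. Hence its entries lie in $\varphi(D^1)$. ∎

### 4.3. Removing the log structure

**Proposition 4.4.** *Let $r=0$ and let $P$ be a crystal with $s=\infty$. Suppose $N_y(P)=0$ at all unramified points, and $P$ is $a_\emptyset$-small at all classical points. Then $P$ comes from the non-logarithmic site.*

*Proof.* Modulo $u$, the cocycle $U$ is the Taylor series of a connection on $(P/u)[1/p]$. Its $d\log u$-component vanishes at all Teichmüller points, so $U\bmod u$ does not involve $x_0$.

Suppose $U=U'+u^jV$ with $j\ge1$, where $U'$ is over $D_\emptyset^1$ and $V$ involves only $m_0>j$. By the cocycle condition,
$$p_2V\cdot p_0U+x_{0,1}^j\,p_2U\cdot p_0V-p_1V\pmod u$$
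has degree $\le j$ in $(x_{0,1},x_{0,2})$. Apply $\sigma_1\circ\partial/\partial x_{0,2}$. The first term vanishes, and the second becomes $x_0^{j-1}$ times a matrix independent of $x_0$. So $V\bmod u$ has degree $\le j$ in $x_0$, and is therefore zero. By induction, $U$ has entries in $\widehat D_\emptyset^1$.

Put $\phi=\rho_0/a$. The coefficient of $(\pi z_0)^{[m]}$ in $(1+az_0)^\phi$ is $E'(\pi)^m\phi(\phi-1)\cdots(\phi-m+1)$. It tends to zero by $a_\emptyset$-smallness [GMW, Lem. 13.5]. By (3.1), $U$ is polynomial modulo $\mathfrak m$, and Lemma 4.2 applies. ∎

## 5. Decompletion modulo $p^s$

Let $D_n^\bullet=\varphi^{-n}(D^\bullet)$, and let $D_\infty^\bullet$ be the $(p,u)$-completed colimit. This is the Čech nerve of the cover $S_{\rm perf}$ in the perfect site. A perfect crystal modulo $p^s$ has *level $\le n$* if it descends to $D_n^\bullet/p^s$.

For a crystal $P$, put $H_n^i(P)=H^i(P\otimes D_n^\bullet)$. By Construction 3.2, the transition maps $D_n^\bullet\to D_{n+1}^\bullet$ are injective modulo $p$.

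**Proposition 5.1.** *Let $P$ be a crystal modulo $p^s$, with $s<\infty$, and put*
$$Q(P)=\mathrm{Cone}(P\otimes D_0^\bullet\to P\otimes D_\infty^\bullet).$$

1. *If $s=1$ and $b=pe(d+1)$, then $Q(u^bP)\to Q(P)$ is zero on cohomology.*
2. *We have $\varinjlim_n H^i_n(P)=H^i_\infty(P)$. The transition maps are bijective for $i=0$ and injective for $i=1$.*

*In particular, $P\mapsto P^{\rm perf}$ is fully faithful for every $s\le\infty$.*

*Proof.* By dévissage, assume $s=1$. Lemma 3.4 gives
$$P\otimes(D_1^\bullet/D_0^\bullet)\simeq\varphi^*P\otimes(D^\bullet/B^\bullet_{(d+1)}).$$
The right side is zero in degree $0$, and its terms are killed by $u^c$, where $c=e(d+1)$. So the inclusion $u^cP\subset P$ induces zero on its cohomology. The same holds for $D_l/D_{l-1}$ and crystals over $D_{l-1}$, with $u^{c/p^{l-1}}$ in place of $u^c$.

Let $y\in u^bP\otimes D_n^i$ satisfy $dy\in u^bP\otimes D_0^{i+1}$. Put $s_l=b(1-p^{-l})$, so that $s_l-s_{l-1}\ge c/p^{l-1}$. For $l=n,\dots,1$ in turn, we can change $y$ by a coboundary to move it from $u^{s_l}P\otimes D_l^i$ into $u^{s_{l-1}}P\otimes D_{l-1}^i$. This proves (1) with $\varinjlim D_n$ in place of $D_\infty$.

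Consequently, the cones for $\{u^jP\}_j$ formed with $\varinjlim D_n$ have pro-zero cohomology. Since $P\otimes D_0^\bullet$ is $u$-complete, completion does not change the cohomology of $P\otimes\varinjlim D_n^\bullet$. Both assertions follow. ∎

**Theorem 5.2.** *Every perfect crystal modulo $p^s$, with $s<\infty$, has finite level.*

*Proof.* Local descents glue by full faithfulness. Obstruction classes and deformations are defined at a finite level by Proposition 5.1(2). So we may assume that $s=1$ and that the crystal is free, with cocycle $U$.

Modulo $u$, the matrix $U-1$ comes from $\ker\sigma$ at a finite level. By Construction 3.2(c), after a Frobenius pullback we have $U\equiv1\bmod u^{2b+1}$.

Suppose that $j\ge2b+1$ and that we have a matrix $V\equiv1\bmod u^{b+1}$ over $D_0^1$ with
$$\partial V\equiv0\ \text{ in }D_0^2/u^j,\qquad U\equiv V\ \text{ in }D_\infty^1/u^j.$$
Initially we take $V=1$. The entries of $(\partial V,\,U-V)$ are $1$-cocycles of the cone with coefficients in $u^j/u^{j+b+1}$.

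Apply Proposition 5.1(1) in degree $2$ and then in degree $1$. These classes lift to $Q(u^j)$ after reduction modulo $u^{j+1}$, and then vanish with coefficients in $u^{j-b}/u^{j+1}$. So there are matrices $f$ over $u^{j-b}D_0^1$ and $y$ over $u^{j-b}D_\infty^0$ with
$$\partial V+df\equiv0,\qquad U-V\equiv f+dy\pmod{u^{j+1}}.$$

Replace $V$ by $V+f$, and change the basis by $1-y$. All product terms are divisible by $u^{j+1}$, so our assumptions now hold for $j+1$. The process converges to a cocycle over $D_0^1$ that is cohomologous to $U$. ∎

## 6. Bounding the level: the arithmetic case

In this section $R=\mathcal O_K$. The cosimplicial ring $D^\bullet/\mathfrak m$ is the cobar construction of $k\langle z\rangle$, whose comodules are vector spaces with a locally nilpotent endomorphism. By dévissage, $H^2_n$ vanishes on finitely generated stratified modules for $n<\infty$.

Each $g\in G_K$ gives a map $D^1_\infty\to A_{\inf}$ with $u\mapsto[\pi^\flat]$ and $ux\mapsto g[\pi^\flat]$. Composing with $\theta_j$ turns cocycles into Galois cocycles over $\mathcal O_C$.

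**Lemma 6.1.** *There is a constant $c_1$ with the following property. For each $\rho\in\mathcal O_K$, there is an additive cocycle $f_\rho\in D^1$ with residue $p^{c_1}\rho$, such that $\theta_{-j}(f_\rho)$ is a coboundary in $\mathcal O_C$ for all $j\ge1$.*

*Proof.* In $\mathcal O_K\otimes_WD^1$, the element $u-\pi$ divides $E$. So
$$w=\frac{1-\pi/(ux)}{1-\pi/u}=1+\pi\,\frac{E}{u-\pi}\,\frac zx$$
is a multiplicative cocycle congruent to $1$ modulo $\pi$. For $\beta\in\mathcal O_K$, the element $\mathrm{Tr}_{\mathcal O_K/W}(\beta\log w)$ is an additive cocycle in $D^1[1/p]$. Its denominator is bounded independently of $\beta$.

In $K\otimes_WK$, the image of $E/(u-\pi)$ is $E'(\pi)$ on the diagonal factor and zero on the others. So this cocycle has residue $a\beta$.

Under $\theta_{-j}$, the element $u$ maps to $\pi^{1/p^j}$, and the cocycle becomes the coboundary of
$$\mathrm{Tr}\big(\beta\log(1-\pi\otimes\pi^{-1/p^j})\big).$$
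In each factor of $\mathcal O_K\otimes_{W,\varphi^{-j}}C$, the element $\pi\otimes\pi^{-1/p^j}$ has valuation at least $(1-1/p)/e$. So the logarithm converges and is bounded uniformly in $j\ge1$. Multiplying by a fixed power of $p$ proves the lemma. ∎

**Proposition 6.2.** *There is a constant $c\ge3$, depending only on $K$, with the following property. Let $M$ be a perfect crystal of de Rham type on $\mathcal O_K$. Suppose that $M/p^c$ descends to a crystal whose cocycle is $\equiv1\bmod E^c$. Then $M$ has level $0$.*

*Proof.* Take $c_0$ and $F_1$ from Lemma 2.4, with $F_0=K$, and put $G=G_{F_1}$.

By Lemma 4.1, an additive cocycle in $D^1/(E,p^c)$ equals its residue times $\eta=a^{-1}\log(1+az)$. The Galois cocycle $1+az$ defines $C(1)$, so $\eta$ is nonzero in the line $H^1(G,C)$. The image of $H^1(G,\mathcal O_C)$ in this line is bounded [Ta]. Hence there is a $c_2$, independent of $c$, such that for $\rho\in\mathcal O_K$,
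$$\rho\,\eta=0\text{ in }H^1(G,\mathcal O_C/p^c)\quad\Longrightarrow\quad\rho\in p^{c-c_2}\mathcal O_K.\tag{6.1}$$
Take $c\ge\max(c_0,\,c_1+c_2+3)$.

Suppose that $M/p^s$ has level $0$, where $s\ge c$. We prove the same for $M/p^{s+1}$. Since $H^2_0=0$, the descent of $M/p^s$ lifts to a crystal $P$ modulo $p^{s+c}$. Put $L=\mathrm{End}(P/p^c)$. The difference between $M/p^{s+c}$ and $P^{\rm perf}$ is a class
$$\gamma\in H^1_\infty(L)=\bigcup_nH^1_n(L).$$

The crystal $L$ is trivial modulo $E^c$, and $\varphi^j(E)^c\in(p^c,E)$ for $j\ge1$. So for $j,n\ge1$ we have maps
$$\mathrm{sp}_j:H^1_\infty(L)\to H^1(G,M_h(\mathcal O_C/p^c)),\qquad\mathrm{res}_n:H^1_n(L)\to M_h(\mathcal O_K/p^c).$$
The first is induced by $\theta_j$, and the second takes the residue after applying $\varphi^n$. Both factor through the cohomology of $L/E^c$. On $H^1_n(L)$ we have $\mathrm{sp}_n=\mathrm{res}_n\cdot\eta$. We need three facts.

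1. *We have $p^2\mathrm{sp}_j(\gamma)=0$ for all $j\ge1$.* The cocycle of $P$ maps to $1$ under $\theta_j$, by Construction 3.2(c). So the cocycle of $M\otimes_{\theta_j}\mathcal O_C$ is $1+p^s\eta'$, where $\eta'$ represents $\mathrm{sp}_j(\gamma)$. Now apply Lemma 2.4.
2. *The kernel of $\mathrm{res}_n$ is contained in $H^1_{n-1}(L)$.* Apply Proposition 4.3(i) to the lift of $\varphi^{n*}P/p^s$ defined by the class, and use full faithfulness.
3. *For each integral matrix $\rho$ there is $\gamma'\in H^1_n(L)$ with $\mathrm{res}_n\gamma'=p^{c_1}\rho$ and $\mathrm{sp}_j\gamma'=0$ for $1\le j<n$.* Take $\varphi^{-n}(f_\rho)$ entrywise in $H^1_n(L/E^c)$, and lift it using $H^2_n=0$.

Suppose $\gamma\in H^1_n(L)$ with $n\ge1$. By (1) and (6.1), $\mathrm{res}_n\gamma$ is divisible by $p^{c_1+1}$. By (3) and (2), there is a $\gamma'$ such that $\gamma-p\gamma'$ lies in $H^1_{n-1}(L)$ and has the same $\mathrm{sp}_j$ as $\gamma$ for $j<n$. We may therefore repeat the argument with no further loss. We obtain
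$$\gamma\in H^1_0(L)+pH^1_\infty(L).$$
So the image of $\gamma$ in $H^1_\infty(L/p)$ has level $0$, and hence so does $M/p^{s+1}$. The descents for varying $s$ are compatible by full faithfulness, and their limit descends $M$. ∎

## 7. Bounding the level: the general case

**Proposition 7.1.** *Let $R$ be small and $2\le s<\infty$. Let $P$ be a free crystal modulo $p^s$ with cocycle $U\equiv1\bmod(p,E^2)$, such that $P/p^{s-1}$ is a Frobenius pullback. If $y^*P$ has zero residue for every unramified point $y$, then $P$ has zero residue.*

*Proof.* Vanishing of the residue can be checked étale locally on the smooth locus. So assume $r=0$. Restriction to Teichmüller points gives $\rho_0=0$.

**Step 1: the residue is killed by $\pi$.** Let $\mathfrak r\subset R/p^s$ be the ideal generated by its entries. By Lemma 4.1(1), this is the smallest ideal modulo which $P/\mathcal I$ is pulled back from an $R$-module. Hence it can be computed with any Breuil–Kisin prism.

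Fix an unramified point $y$, which we may assume rational. Choose étale coordinates $t_1,\dots,t_d$ vanishing at $y$, and use the prism with $\delta(t_i)=0$. By Lemma 3.1, its self-product modulo $E$ is the divided power algebra on $z_0$ and $v_i=(t_i'-t_i)/E$. So Lemma 4.1(1) holds for it too. Let $(\rho_i')$ be the residue in this chart.

The points with Teichmüller $t$-coordinates give $\rho_0'=0$. Next consider the point congruent to $y$ with $t_i=\pi$ and $t_j=0$ for $j\ne i$. It comes from a $\delta$-map with $t_i\mapsto u$, which sends $v_i$ to $uz_0$. So $\pi\rho_i'$ vanishes at this point.

Thus, if $\mathfrak r\subset(\pi^l)$ with $l\le es-2$, then $\pi^{-l}\mathfrak r$ vanishes at the specialization of $y$. Since $y$ is arbitrary, $\mathfrak r\subset(\pi^{l+1})$. Hence $\pi\mathfrak r=0$.

**Step 2: integrability.** Return to the original chart. Write $U=U'+p^{s-1}c$, with $U'$ over $B^1$ and $\sigma U'=1$. Replace $c$ by one of its entries, and work modulo $p$, where $E=u^e$. Then $\sigma c=0$, and the cocycle condition gives $dc\in B^2_{(2)}$. The residue of $c$ is divisible by $u^{e-1}$, and its $0$-th component vanishes.

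Let $c_i$ be obtained from $c$ by setting $x_j=1$ for all $j\ne i$. This operation commutes with faces, so Lemma 4.1(2) applies in one variable. It gives $c_0\in ED^1$. For $i\ge1$, the faces in the variable $x_i$ fix $u$, so two applications give $uc_i\in B^1_{(2)}$. Therefore
$$c_i=u^{e-1}\omega z_i+u^{2e-1}V,\qquad\omega\in S/p.$$

Let $\tau_j$ be the substitution $T_j\mapsto T_jx_j$. Pull $dc$ back along the two maps $D^2\to D^1$ that move $T_0$ and $T_i$ in the two possible orders. Subtracting gives
$$(\tau_0-1)c_i-(\tau_i-1)c_0\in B^1_{(2)}.$$
The second term lies in $E^2D^1$. For the first, we have
$$\tau_0V\equiv V\bmod u,\qquad\tau_0\omega\equiv\omega\bmod uE,\qquad\tau_0(u^{e-1}z_i)=x_0^{-1}u^{e-1}z_i,$$
the first congruence following from Construction 3.2(a). So
$$(\tau_0-1)c_i\equiv-u^{2e-1}\omega\,z_0z_i\bmod E^2.$$
In an element of $B^1_{(2)}$, the coefficient of $z_0z_i$ is divisible by $E^2$. Hence $u\mid\omega$, and the residue vanishes. ∎

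**Theorem 7.2.** *Let $\mathfrak X$ be quasi-compact and semi-stable. A perfect crystal $\mathbb M$ that is of de Rham type at all unramified points has finite level.*

*Proof.* We work on a small chart. Let $c$ be the constant of Proposition 6.2 for the completed maximal unramified extension $\breve K$. By Theorem 5.2 and Construction 3.2(c), we may shrink the chart and take a Frobenius pullback so that $\mathbb M/p^c$ descends to a free crystal with cocycle $\equiv1\bmod E^c$. By Proposition 6.2, $y^*\mathbb M$ then has level $0$ over $\breve K$ for every unramified point $y$.

Suppose $\mathbb M/p^{s-1}$ has level $0$, where $s>c$. Let $n$ be the least level of $\mathbb M/p^s$, and let $P$ descend $\varphi^{n*}\mathbb M/p^s$. Assume $n\ge1$.

By full faithfulness, each $y^*P$ is a Frobenius pullback over $\breve K$, so it has zero residue. Propositions 7.1 and 4.3(i) show that $P$ is a Frobenius pullback. This contradicts the minimality of $n$. So every $\mathbb M/p^s$ has level $0$, and we pass to the limit. ∎

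## 8. Global prismatic crystals

**Definition 8.1.** Let $M$ be a perfect crystal of de Rham type on $\mathcal O_K$. By Theorem 7.2, $\varphi^{n*}M=P^{\rm perf}$ for some $n$ and some crystal $P$. Put
$$N(M)=p^{-n}(\varphi^{-n})^*N(P).$$
This is independent of $n$.

*Proof of Theorem 1.2.* Both categories satisfy étale descent. Full faithfulness follows from Proposition 5.1, together with the inclusion $D_\emptyset^\bullet\subset D^\bullet$ when $*=\emptyset$.

The three conditions are necessary. Condition (1) follows from Construction 3.2(c), and (2) from [GMW, Thm. 1.4]. Condition (3) follows from Definition 3.3 and the basis of $D^1_\emptyset$.

Conversely, assume the conditions on $Y$. By Lemma 2.3, conditions (1) and (2) hold at all classical points. By Theorem 7.2, $\varphi^{n*}\mathbb M=P^{\rm perf}$ for some $n$ and $P$.

In a smooth chart, the stratification gives an integrable log connection on $(P/u)[1/p]$. Its $d\log u$-component is a horizontal endomorphism that specializes to the operators $N_y(P)$. So its characteristic polynomial is locally constant, and its vanishing locus is open and closed. The smooth locus of each irreducible component of the special fibre is connected. Hence (3) holds at all unramified points.

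We may now work on a small chart. Suppose $n\ge1$. Since $\phi_n=0$, formula (3.1) shows that $P$ has zero residue. The operators $N_y(P)=p^n\varphi^{n*}N(\mathbb M_y)$ are topologically nilpotent by (3). The representations $\varphi^{(n-1)*}\mathbb M_y$ are $a$-small, by (1) if $n\ge2$ and by (2) if $n=1$.

Proposition 4.3(ii) therefore lowers $n$ by one. By induction, $\mathbb M$ is log-prismatic. When $*=\emptyset$, Proposition 4.4 finishes the proof. ∎

## 9. $\mathbb A_{\inf}$-local systems and monodromy

Let $R$ be a small domain. Let $\overline R$ be its normalization in the universal finite étale cover of $R[1/p]$, with Galois group $G$.

**Lemma 9.1.** *Let $U:G\to\mathrm{GL}_h(A_{\inf}(\overline R))$ be a continuous cocycle, defining a local system $\mathbb M$. Suppose that inertia acts trivially on $\mathbb M_y\otimes W(\bar k)$ at every classical point $y$. Then $\mathbb M$ comes from a perfect crystal on $R$.*

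*Proof.* Write $W(\mathcal R^\bullet)$ for the Čech nerve of $A_{\inf}(\overline R)$ in the perfect site, and put $\varpi=\pi^\flat$. The universal property gives
$$\mathcal R^l[1/\varpi]=\mathrm{Cont}(G^l,\overline R^\flat[1/\varpi]),\qquad\mathcal R^l/\sqrt\varpi=(\overline R^{\otimes_R(l+1)}/p)_{\rm perf}.$$
Since $\mathcal R^l$ is perfect, its ideal $\sqrt\varpi$ maps isomorphically onto the topologically nilpotent elements of $\mathcal R^l[1/\varpi]$. So $\mathcal R^l$ is the ring of continuous functions $G^l\to\overline R^\flat$ whose reduction modulo $\sqrt\varpi$ descends to the perfection of $\mathrm{Spec}\,\overline R^{\otimes(l+1)}/p$.

Let $\bar U$ be the reduction of $U$ modulo $W(\sqrt\varpi)$ and $p^s$. It comes from the normalization $R'$ of $R$ in a finite Galois cover, with group $\Gamma$. On the stabilizer of a $\bar k$-point $\bar y$ of $R'$, the map $g\mapsto\bar U_g(\bar y)$ is a homomorphism. We claim that it is trivial.

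If not, it defines a nontrivial Galois cover of $R^{\rm sh}[1/p]$, where $R^{\rm sh}$ is the strict henselization under $\bar y$. By purity, this cover ramifies along a component of the special fibre. Now use [KS, Lem. 2.4]: a Galois cover of prime degree that ramifies along a divisor of a normal excellent local scheme remains ramified on the normalization of some curve. Apply this to a subgroup of prime order of the inertia group. The resulting curve gives a classical point at which inertia acts nontrivially, contrary to the hypothesis.

By the cocycle condition, the Witt coordinates of $\bar U$ are therefore constant on the geometric fibres of the finite surjection
$$\Gamma\times\mathrm{Spec}\,R'/p\longrightarrow\mathrm{Spec}\,(R'\otimes_RR')/p.$$
They descend after perfection, since $\mathcal O$ is a $v$-sheaf on perfect schemes [BS17, Thm. 4.1]. Thus $U$ is a cocycle over $W(\mathcal R^1)$.

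Finite projective $W((-)^\flat)$-modules satisfy $p$-complete arc descent on perfectoid rings [Ito], and $R\to\overline R$ is an arc cover. So $U$ defines a perfect crystal. ∎

*Proof of Theorem 1.3.* Condition (2) implies (1) by Construction 3.2(c), since Sen operators are unchanged by finite extensions.

Assume (1). By Lemma 2.3, every classical fibre is of de Rham type. Étale locally, $\mathbb M$ is free on a pro-finite étale cover, so it is given by a continuous cocycle $U$. After a further finite étale cover, $U\equiv1\bmod(p^2,(\ker\theta)^2)$.

By Hartl's theorem [Ha], a quasi-compact smooth rigid space has an étale cover with a semi-stable model over a finite extension of $K$. So we may assume that $X$ is the generic fibre of a small domain $R$.

By Proposition A.1, inertia acts on each $\mathbb M_y\otimes W(\bar k)$ through a finite subgroup of $1+p^2M_h(W(\bar k))$. That group is torsion-free, so the action is trivial. By Lemma 9.1, $\mathbb M$ is a perfect crystal. By Theorem 7.2, it has level $\le n$ for some $n$.

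Adjoin $p^l$-th roots of $T_0,\dots,T_r$. This is finite étale on the generic fibre and gives a small algebra over $K(\pi^{1/p^l})$. On Čech nerves it sends $x_i$ to $x_i^{p^l}$ for $i\le r$, so it multiplies the monodromy operators by $p^l$. It also multiplies $a$ by $p^l$, and it does not change the Sen weights. For $l\gg0$, all conditions of Theorem 1.2 hold. ∎

*Proof of Corollary 1.4.* (1) Necessity is clear. For the converse, note that $\theta_n(\mathcal I)=(p)$ for $n\ge1$. So Frobenius identifies all the $\phi_n$ with $n\ge1$, and they vanish everywhere by Lemma 2.3.

The modules $\mathbb M_y\otimes B_{\rm dR}^+$ and $\varphi^*\mathbb M_y\otimes B_{\rm dR}^+$ are stable lattices in one $B_{\rm dR}$-representation. So $\phi_0$ has integer eigenvalues. The operator $N$ is conjugate to $p\varphi^*N$, so it is nilpotent. Theorem 1.2 applies, and the Frobenius descends by full faithfulness.

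(2) Let $T$ be the lattice. By Fargues' theorem [SW, Thm. 14.1.1], there is a $G_K$-equivariant Breuil–Kisin–Fargues module $M$ with étale realization $T$ and
$$\varphi^*M\otimes B_{\rm dR}^+=D_{\rm dR}(T[1/p])\otimes_KB_{\rm dR}^+.$$
The action is continuous, since $M/p^s$ is a lattice in $T\otimes W_s(C^\flat)$. We have $\phi_1=0$, so $M$ is of de Rham type. Apply Theorem 1.3 and full faithfulness. ∎

## Appendix A. Finiteness of inertia

A compact subgroup of $\mathrm{GL}_h(W(\bar k))$ need not be a $p$-adic Lie group, so the theorem of [Sen] does not apply directly. We adapt Sen's ramification argument.

**Proposition A.1.** *If $M$ is an $A_{\inf}$-representation of de Rham type, then inertia acts on $M\otimes W(\bar k)$ through a finite quotient.*

*Proof.* We may assume $k=\bar k$. Let $U$ be a cocycle for $M$, and let $\rho:G_K\to\mathrm{GL}_h(W)$ be its reduction. After a finite extension, $\rho\equiv1\bmod p^2$, and the conclusion of Lemma 2.4 holds for every $\theta_m(U)$ with $m\ge1$ and every finite $F/K$. Suppose $\rho\ne1$. Let $F_n$ be the field cut out by $\rho\bmod p^n$.

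**Step 1: coboundaries.** On $G_{F_n}$, write
$$(\rho-1)/p^n\equiv\sum_i\eta_iw_i\bmod p^n.$$
Here the sum is finite, the $w_i\in W$ are $\mathbb F_p$-independent modulo $p$, and the $\eta_i$ are homomorphisms to $M_h(\mathbb Z/p^n)$. Call the entries of the $\eta_i$ *coordinates*.

The entries of $U-\rho$ range over a compact subset of $W(\mathfrak m_{C^\flat})$. So $\theta_m(U)\equiv\varphi^m(\rho)\bmod p^{2n}$ for $m\gg0$. By Lemma 2.4, $p^2\sum_i\eta_i\varphi^m(w_i)$ is a coboundary in $\mathcal O_C/p^n$ for all such $m$. The Moore determinant $\det(\varphi^{m+j}w_i)$ is a unit. Hence $p^2\eta$ is a coboundary in $\mathcal O_C/p^n$ for every coordinate $\eta$.

**Step 2: ramification.** Normalize the upper numbering of each field by dividing by its absolute ramification index. For a character $\eta$ with $p\eta\ne0$, local class field theory [Se] gives the following inequality between breaks:
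$$b(\eta)\ge\min\big(p\,b(p\eta),\ b(p\eta)+1\big).\tag{A.1}$$

Let $t_n$ be the largest break of $F_n/K$, and put $g_n=t_{n+1}-t_n\ge0$. The sequence $t_n$ is not eventually constant. Indeed, if it were eventually equal to $t$, then $\rho(G_K^t)$ would be nontrivial and killed by $p$, which is impossible in $1+p^2M_h(W)$.

For $t>t_n$ we have $G_K^t=G_{F_n}^{\,t-t_n+\beta_n}$, for some $\beta_n\ge0$. If $g_n>0$, choose a coordinate $\eta$ that is nontrivial modulo $p$ on $G_K^{t_{n+1}}$. Let $b_j$ be the break of $\eta\bmod p^j$. Then
$$b_1=g_n+\beta_n,\qquad b_2\le g_n+g_{n+1}+\beta_n.$$
By (A.1), $g_{n+1}\ge\min(g_n,1)$. So the $g_n$ are eventually bounded below by a positive constant. Applying (A.1) again gives $b_n\ge n-O(1)$.

**Step 3: a contradiction.** Let $F'/F_n$ be the cyclic extension of degree $p^n$ cut out by $\eta$, and choose $\gamma$ with $\eta(\gamma)=1$. At least half of its characters are faithful. By the conductor–discriminant formula, its different has $p$-adic valuation at least $b_n/2$. So every trace from $\mathcal O_{F'}$ to $F_n$ has valuation at least $b_n/2-1$.

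By Step 1 and Ax's theorem, there are $y,w\in\mathcal O_{F'}$ with
$$(\gamma-1)y=p^2+p^{n-2}w.$$
Taking traces gives $\mathrm{Tr}(w)=-p^4$. This is impossible for $n\gg0$. ∎
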